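\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\frakL}{\mathfrak{L}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Len}{Length}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ad}{ad}

\title[Singular sets of length minimizers]{Adjoint connections and singular sets of length minimizers in sub-Riemannian geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

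\begin{document}

\begin{abstract}
We show that a length minimizer of a smooth sub-Riemannian manifold, parametrized by arc length, need not be of class $C^1$. We also determine where regularity can fail. Every minimizer is smooth on an open and dense set of times. Conversely, every closed nowhere dense set, even one of positive measure, is the set of discontinuities of the velocity of a minimizer for a rank three structure on $\R^5$. In both parts, the first variation is expressed through a compatible affine connection and its adjoint.
\end{abstract}

\maketitle

\section{Introduction}

On a Riemannian manifold, shortest curves solve the geodesic equation and are therefore smooth. On a sub-Riemannian manifold $(M,\calE,g)$ this argument covers only the normal geodesics. Montgomery \cite{Mon94} found minimizers which are not normal, and Liu and Sussmann \cite{LiSu95} showed that they are common in rank two. The regularity of such minimizers is one of the basic problems of the subject, see \cite[Chapter~10]{Mon02} and \cite{Agr14}.

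Progress has come from two directions. On the positive side, Hakavuori and Le~Donne \cite{HaLD16}, building on \cite{LeMo08}, proved that minimizers have no corners, and by \cite{MPV18} they have at least one tangent line at each point. Minimizers are known to be $C^1$ in rank two and step at most four \cite{BCJPS20}, for real analytic structures in dimension three \cite{BFPR22}, and for metabelian distributions of rank two \cite{LPS24}. For real analytic structures, Sussmann \cite{Sus14} showed that they are analytic on an open and dense set of times. On the negative side, Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti and Socionovo \cite{CJM25} found a minimizer which is $C^2$ but not $C^3$ at an end point. Rossi, Schiavoni Piazza and Socionovo \cite{RSS26} obtained a singularity at an interior point. To our knowledge, all minimizers found so far are $C^1$, and it has remained open whether this must be so.

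Our aim is to answer this question for smooth structures and to describe all possible singular sets. For a curve $\gamma$, let $\Sing(\gamma)$ be the closed set of times that have no neighborhood on which $\gamma$ is $C^\infty$.

\begin{theorem}[Singular sets of minimizers] \label{th:Main}
\
\begin{enumerate}[\rm (a)]
\item If $\gamma$ is a unit speed length minimizer in a smooth sub-Riemannian manifold, then $\Sing(\gamma)$ is nowhere dense.
\item Let $K \subset [0,1]$ be non-empty, closed and nowhere dense. Then there is a complete, smooth, bracket-generating sub-Riemannian structure on $\R^5$, of rank $3$ and step at most $26$, with a unit speed length minimizer $\gamma:[0,1] \to \R^5$ such that
\begin{enumerate}[\rm (i)]
\item $\gamma$ is differentiable at every time and $\Sing(\gamma) = K$;
\item $\dot \gamma$ is discontinuous at every point of $K$;
\item no unit speed minimizer from $\gamma(0)$ to $\gamma(1)$ is $C^1$.
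\end{enumerate}
\end{enumerate}
\end{theorem}

Taking $K = \{1/2\}$ gives a minimizer which fails to be $C^1$ at one interior point. Taking a Cantor set of positive measure gives a minimizer whose velocity is not even continuous almost everywhere. Part~(a) carries Sussmann's theorem over to the smooth category and shows that (b) is optimal. The phenomenon does not depend on singular points of the distribution.

\begin{corollary} \label{cor:Main}
Unit speed minimizers which are not $C^1$ exist for smooth structures of any rank $m \geq 3$ in any dimension $n \geq m+2$. They also exist for smooth equiregular structures of rank $3$.
\end{corollary}

Our structures are not real analytic, and we do not decide whether minimizers are $C^1$ for analytic structures, in Carnot groups, or in rank two. The number $26$ has not been optimized.

We express the first variation in the formalism used by Grong \cite{Gro20} to compute sub-Riemannian curvature. Velocities are measured with a compatible connection $\nabla$, while extremals are parallel for its adjoint $\hat \nabla$, and the difference between the two is recorded by \emph{twist polynomials}. We apply this comparison to curves whose velocity is only measurable. For (a), we show that on a suitable interval either the adjoint transport imposes a linear condition on the velocity, which lowers the rank, or the curve is normal. For (b), in these terms, a Lagrange multiplier acts on the velocity only through the twist. Normal geodesics with unrelated multipliers can therefore be joined smoothly where the twist vanishes. We join infinitely many of them, and add one coordinate which prevents a competitor from trading length between the pieces.

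Several other ideas are borrowed. The induction on the rank through lifts of the curve follows the strategy of \cite{Sus14}. What is added is a stability property which replaces analyticity. Constraining a curve by the integral of a square goes back to \cite{Mon94,LiSu95}, and correcting end points by small closed curves is familiar from \cite{LeMo08,HaLD16,CJM25}. Mietton and Rizzi \cite{MiRi20} used a change of multiplier along an abnormal segment to produce branching geodesics.

\

\paragraph{\it Structure of the paper and main results}
Section~\ref{sec:Con} describes the adjoint connection along a horizontal curve and gives the first variation in the form needed later. In Section~\ref{sec:Dense} we introduce stable curves and prove Theorem~\ref{th:Dense}, which contains Theorem~\ref{th:Main}~(a). Section~\ref{sec:Model} solves a model problem in the plane. In Section~\ref{sec:Example} its solutions are assembled into the curve of Theorem~\ref{th:Main}~(b). The central estimate there is Proposition~\ref{prop:Length}, whose proof is elementary.

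\section{Horizontal curves and adjoint connections} \label{sec:Con}

\subsection{Sub-Riemannian structures and minimizers}
A \emph{sub-Riemannian structure} on a manifold $M$ is a smooth subbundle $\calE \subseteq TM$ of rank $m \geq 1$ with a smooth fiber metric $g$. A Lipschitz curve is \emph{horizontal} if it is tangent to $\calE$ almost everywhere, and its length is $\int |\dot \gamma|_g \, dt$. A \emph{minimizer} is a horizontal curve which is shortest among those with the same end points.

We call $(M,\calE,g)$ a \emph{sub-Riemannian manifold} if $M$ is connected and $\calE$ is bracket-generating. Let $d_g$ then be the induced distance, and let $\varrho$ be any Riemannian distance. By the ball-box theorem \cite[Chapter~2]{Mon02}, each point has a neighborhood on which
\begin{equation} \label{BallBox}
d_g \leq C \varrho^{\theta}
\end{equation}
for some $C, \theta >0$. We will also need structures which are not bracket-generating, so this property is assumed only when stated.

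\subsection{The adjoint connection and the twist}
We work on an open set with a frame $X_1, \dots, X_n$ such that $X_1, \dots, X_m$ is an orthonormal basis of $\calE$. Let $\nabla$ be the connection for which this frame is parallel. It is compatible with $(\calE,g)$ and has torsion $T(X_i,X_j) = -[X_i,X_j]$. Its \emph{adjoint} \cite{Dri92,Gro20} is
$$\hat \nabla_X U = \nabla_X U - T(X,U) = \nabla_U X + [X,U].$$

Let $\gamma:[a,b] \to M$ be horizontal with \emph{control} $u \in L^\infty([a,b],\R^m)$, meaning that $\dot \gamma = \sum_{i=1}^m u_i X_i$. The two covariant derivatives along $\gamma$ are related by
$$\hat D_t = D_t + P_1, \qquad P_1 = - T(\dot \gamma, \, \cdot \,).$$
We call $P_1$ the \emph{twist}. Along a normal geodesic it is the first of the twist polynomials of \cite[Section~5.3]{Gro20}. The higher ones involve derivatives of $u$, which are not available to us. Instead, we will iterate by lifting the curve to $T^*M$.

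Since $\nabla X_i = 0$, every vector field $U$ satisfies
\begin{equation} \label{HatD}
\hat D_t U = \sum_{i=1}^m u_i [X_i,U],
\end{equation}
and this equals $P_1 U$ when $U$ belongs to the frame. Hence a one-form $\lambda(t)$ along $\gamma$ is $\hat \nabla$-parallel if and only if
\begin{equation} \label{Parallel}
\frac{d}{dt} \lambda(U) = \sum_{i=1}^m u_i \, \lambda([X_i,U]) \qquad \text{for all vector fields $U$}.
\end{equation}
Equivalently, $\dot \lambda = \sum_i u_i \, \hat h X_i$, where $\hat h$ denotes the $\hat \nabla$-horizontal lift to $T^*M$.

The curve $\gamma$ is \emph{abnormal} if some non-zero $\hat \nabla$-parallel form along it vanishes on $\calE$. It is \emph{normal} if $u_i = \lambda(X_i)$ for some $\hat \nabla$-parallel form $\lambda$, see \cite[Section~3.2]{Gro20}. In the latter case $\lambda$ solves the smooth equation $\dot \lambda = \sum_i \lambda(X_i) \hat h X_i$, so $\gamma$ is smooth.

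\subsection{The first variation}
Let $\ve \mapsto u^\ve \in L^\infty$ be a smooth family of controls with $u^0 = u$, and let $\sigma_\ve$ be the corresponding horizontal curves starting at $\gamma(a)$. The variation field $J = \partial_\ve \sigma_\ve$ solves the linearized equation. By the definition of the torsion, this equation reads
\begin{equation} \label{Variation}
\hat D_t J = \sum_{i=1}^m (\partial_\ve u_i^\ve) X_i, \qquad J(a) = 0.
\end{equation}

\begin{lemma} \label{lemma:Three}
Let $\gamma:[a,b] \to M$ be a unit speed horizontal curve, and let $F$ be a submersion into $\R^d$ defined near $\gamma(b)$. For $\kappa \in \R^d$, let $\lambda_\kappa$ be the $\hat \nabla$-parallel form with $\lambda_\kappa(b) = \sum_j \kappa_j \, dF_j$. Then at least one of the following holds.
\begin{enumerate}[\rm (i)]
\item For some $\kappa \neq 0$, the form $\lambda_\kappa(t)$ vanishes on $\calE$ for all $t$.
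\item The curve $\gamma$ is normal.
\item There are a smooth family $\sigma_\ve$ as above and a constant $c>0$ such that $F(\sigma_\ve(b)) = F(\gamma(b))$ and $\Len(\sigma_\ve) \leq b-a - c\ve$ for small $\ve \geq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ send a control near $u$ to the value of $F$ at the end point of its curve. This is a smooth map on an open subset of $L^\infty$, and \eqref{Variation} gives
$$\langle \kappa, dG_u(\nu) \rangle = \int_a^b \sum_{i=1}^m \nu_i \, \lambda_\kappa(X_i) \, dt.$$
If $dG_u$ is not surjective, we obtain (i). Suppose that it is surjective. If the functional $\nu \mapsto \int \langle u, \nu \rangle dt$ vanishes on $\ker dG_u$, then it equals $\langle \kappa, dG_u \rangle$ for some $\kappa$. Thus $u_i = \lambda_\kappa(X_i)$, which is (ii).

Otherwise, choose $\nu \in \ker dG_u$ with $\int \langle u, \nu \rangle dt <0$. The implicit function theorem gives a smooth family $u^\ve = u + \ve \nu + O(\ve^2)$ along which $G$ is constant. Then
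$$\Len(\sigma_\ve) \leq \frac{1}{2} \int_a^b (1 + |u^\ve|^2) \, dt = b-a + \ve \int_a^b \langle u, \nu \rangle \, dt + O(\ve^2),$$
and (iii) follows.
\end{proof}

\section{Smoothness on an open and dense set} \label{sec:Dense}

\subsection{Stable curves}
Lowering the rank destroys the bracket-generating condition, and in the smooth category it cannot be restored by restricting to an orbit. We keep track of the following consequence of it instead.

\begin{definition}
A unit speed horizontal curve $\gamma$ is \emph{stable} if for every interval $[a,b]$ in its domain there are $C, \theta >0$ and a neighborhood $O$ of $\gamma(b)$ such that
\begin{equation} \label{Stable}
\Len(\sigma) \geq b-a - C \varrho(x,\gamma(b))^\theta
\end{equation}
for every horizontal curve $\sigma$ from $\gamma(a)$ to a point $x \in O$.
\end{definition}

The definition does not depend on the choice of $\varrho$. By \eqref{BallBox} and the triangle inequality, unit speed minimizers in a sub-Riemannian manifold are stable. Theorem~\ref{th:Main}~(a) is therefore a special case of the next result.

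\begin{theorem} \label{th:Dense}
Let $(\calE,g)$ be any smooth sub-Riemannian structure, not necessarily bracket-generating. If $\gamma$ is a stable curve, then $\Sing(\gamma)$ is nowhere dense.
\end{theorem}

\subsection{Variations transverse to the Lie algebra}
Let $\frakL$ be the real Lie algebra generated by $X_1, \dots, X_m$. The following lemma is our substitute for an integral manifold of $\frakL$.

\begin{lemma} \label{lemma:Flat}
Let $U_1, \dots, U_n$ be a frame with coframe $\alpha_1, \dots, \alpha_n$. Assume that $U_1, \dots, U_d$ belong to $\frakL$ and span $\frakL|_{\gamma(t)}$ for every $t \in [a,b]$. Then for any smooth family $\sigma_\ve$ as in \eqref{Variation}, any $r >d$ and any $k \geq 0$,
$$\sup_{t \in [a,b]} |\alpha_r(\partial_\ve \sigma_\ve(t))| = O(\ve^k) \qquad \text{as $\ve \to 0$.}$$
\end{lemma}

\begin{proof}
Let $\calI$ be the ideal of smooth functions generated by all $\alpha_r(U)$ with $r >d$ and $U \in \frakL$. Its elements vanish along $\gamma$. For such $r$ and $U$, and for $j \leq d$, we have
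$$U_j (\alpha_r(U)) = \alpha_r([U_j,U]) - \sum_{l=1}^n \alpha_l(U) \, \alpha_r([U_j,U_l]).$$
The first term lies in $\calI$. In the sum, the second factor lies in $\calI$ when $l \leq d$, and the first factor does when $l >d$. Hence $U_j \calI \subseteq \calI$ for $j \leq d$.

Write $\partial_\ve \sigma_\ve = \sum_l J_l U_l$. The functions $J_l$ are uniformly bounded for small $\ve$. By \eqref{HatD} and \eqref{Variation}, for $r > d$,
\begin{equation} \label{Transverse}
\dot J_r = - \sum_{i=1}^m \sum_{l=1}^n u_i^\ve J_l \, \alpha_r([X_i,U_l]) + \sum_{i=1}^m (\partial_\ve u_i^\ve) \, \alpha_r(X_i), \qquad J_r(a) = 0.
\end{equation}
Here $\alpha_r(X_i) \in \calI$, and $\alpha_r([X_i,U_l]) \in \calI$ for $l \leq d$.

We show by induction on $k$ that every $f \in \calI$ satisfies $\sup_t |f(\sigma_\ve(t))| = O(\ve^k)$. This is clear for $k=0$. If it holds for $k$, then \eqref{Transverse} is a linear system for $(J_r)_{r>d}$ with bounded coefficients and a source term of size $O(\ve^k)$. By Gr\"onwall's inequality, $J_r = O(\ve^k)$ uniformly in $t$ for $r>d$. For $f \in \calI$ it follows that
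$$\partial_\ve f(\sigma_\ve(t)) = \sum_{l \leq d} J_l \, U_l f + \sum_{r >d} J_r \, U_r f = O(\ve^k).$$
Since $f(\sigma_0(t)) = 0$, we obtain the statement for $k+1$. The estimate for $J_r$ has been proved along the way.
\end{proof}

\subsection{Proof of Theorem~\ref{th:Dense}}
Restrictions of stable curves are stable. It is hence enough to show that every stable curve is smooth on some interval of positive length. We use induction on the rank $m$.

We may assume that $\gamma$ lies in the domain of a frame $X_1, \dots, X_n$. Let $d$ be the maximum of $\dim \frakL|_{\gamma(t)}$, and choose $U_1, \dots, U_d \in \frakL$ which are independent at a point where it is attained. Restrict to a neighborhood of this point and to an interval $[a,b]$ that $\gamma$ maps into it. We can then complete these vector fields to a frame $U_1, \dots, U_n$. We can also find a map $F$ into $\R^d$ whose differential is an isomorphism on $\calD = \mathrm{span}\{U_1, \dots, U_d\}$. By the maximality of $d$, we have $\frakL|_{\gamma(t)} = \calD_{\gamma(t)}$ for all $t \in [a,b]$. We go through the cases of Lemma~\ref{lemma:Three}.

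In case (ii), the curve is smooth on $[a,b]$.

In case (iii), the vector $\partial_\ve \sigma_\ve(b)$ lies in $\ker dF$. The forms $dF_1, \dots, dF_d$ and $\alpha_{d+1}, \dots, \alpha_n$ make up a coframe, so Lemma~\ref{lemma:Flat} gives $\varrho(\sigma_\ve(b), \gamma(b)) = O(\ve^k)$ for every $k$. By \eqref{Stable}, we get $\Len(\sigma_\ve) \geq b-a - O(\ve^2)$. This contradicts (iii), so the case does not occur.

In case (i), we have a $\hat \nabla$-parallel form $\lambda$ which vanishes on $\calE$, while $\lambda(b)$ does not vanish on $\calD_{\gamma(b)} = \frakL|_{\gamma(b)}$. There is hence a largest $j \geq 1$ such that $\lambda(t)$ annihilates all brackets of $X_1, \dots, X_m$ of length at most $j$ for all $t \in [a,b]$. For some bracket $U$ of length $j$, the function
$$f: T^*M \to \R^m, \qquad f_i(p) = p([X_i,U]),$$
is then non-zero at $\lambda(t)$ for all $t$ in some subinterval $[a',b']$. Since $\lambda(U) \equiv 0$, equation \eqref{Parallel} gives
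\begin{equation} \label{Reduce}
\langle u(t), f(\lambda(t)) \rangle = 0 \qquad \text{for almost every $t$.}
\end{equation}
If $m=1$, this contradicts $|u| =1$, which settles the base of the induction.

If $m \geq 2$, define a structure of rank $m-1$ on the open set $\{ f \neq 0\} \subseteq T^*M$ by
$$\tilde \calE_p = \Big\{ \sum_{i=1}^m \nu_i \, \hat h_p X_i \, : \, \langle \nu, f(p) \rangle = 0 \Big\},$$
where the displayed vector has norm $|\nu|$. By \eqref{Reduce}, $\lambda|_{[a',b']}$ is a unit speed horizontal curve for this structure. The projection $T^*M \to M$ is locally Lipschitz, and it sends $\tilde \calE$-horizontal curves to $\calE$-horizontal curves of the same length. Hence $\lambda|_{[a',b']}$ inherits \eqref{Stable} from $\gamma$. By the induction hypothesis, $\lambda$ is smooth on some interval, and so is its projection $\gamma$. \qed

\section{A model problem in the plane} \label{sec:Model}

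\subsection{A constraint which forces a turn}
Fix a smooth function $\phi: \R \to [0,1]$ which is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. For $0 < \ell \leq 10^{-3}$, put $\eta = e^{-1/\ell}$. We will use that
\begin{equation} \label{Eta}
4 \eta \leq \ell, \qquad \eta^{1/12} \leq \ell.
\end{equation}
Let $\calC_\ell$ be the set of Lipschitz curves $c = (x,y)$ in the Euclidean plane which start on the line $y = -4\ell$ and end on the line $y = 4\ell$. The value of $x$ is free at both ends. Define
$$q_\ell(x,y) = \phi(y/\ell) (x^2 + \eta^3), \qquad \Phi(c) = \int_c q_\ell \, dy,$$
and
$$L_\ell = \inf \{ \Len(c) \, : \, c \in \calC_\ell, \ \Phi(c) = 0\}.$$
If $\dot y \geq 0$ almost everywhere, then $\Phi(c) \geq \eta^3 \ell \int \phi >0$. Hence any curve in $\calC_\ell$ with $\Phi(c) = 0$ has $\dot y <0$ on a set of positive measure.

\begin{lemma} \label{lemma:Gain}
We have $8 \ell \leq L_\ell \leq 8 \ell + 4 \eta \leq 9 \ell$. Furthermore, every $c \in \calC_\ell$ satisfies
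\begin{equation} \label{Gain}
\Len(c) \geq L_\ell - 4 \min \{ \eta, |\Phi(c)|^{1/3} \}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $|\Phi(c)| \leq \eta^3$. The curve passes through a point $(x_0,0)$, and by symmetry we may assume that $x_0 \geq 0$. At this point, insert the boundary of the square $[x_0,x_0+r] \times [0,r]$, where $r \leq \eta$. This changes $\Phi$ by $\pm r((x_0+r)^2 - x_0^2)$, with the sign given by the orientation. The change is continuous in $r$ and has absolute value at least $r^3$. We can therefore make $\Phi$ vanish with some $r \leq |\Phi(c)|^{1/3}$, at the cost of length $4r$. This proves \eqref{Gain} for such curves.

The segment on the line $x=0$ has $0 < \Phi \leq 2 \ell \eta^3 \leq \eta^3$, so $L_\ell \leq 8 \ell + 4 \eta$. Finally, every curve in $\calC_\ell$ has length at least $8 \ell \geq L_\ell - 4\eta$. This gives the lower bound for $L_\ell$ and the remaining case of \eqref{Gain}.
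\end{proof}

\subsection{Solutions of the model problem}

\begin{proposition} \label{prop:Model}
There is a smooth unit speed curve $c_\ell = (x,y):[0,L_\ell] \to \R^2$ in $\calC_\ell$ with $\Phi(c_\ell) = 0$ and the following properties.
\begin{enumerate}[\rm (a)]
\item $|x(0)| \leq 243 \ell$.
\item $\dot c_\ell = (0,1)$ on $[0,3\ell]$ and on $[L_\ell-3\ell,L_\ell]$, while $|y| < 2\ell$ between these intervals.
\item $\dot y = 0$ at some time.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $c \in \calC_\ell$ have length at most $9\ell$ and satisfy $\Phi(c) = 0$. Let $x_0$ be its initial value of $x$. Since $\int \phi \geq 1$,
$$0 = (x_0^2 + \eta^3) \, \ell \int \phi + \int_c \phi(y/\ell) (x^2 - x_0^2) \, dy \geq \ell x_0^2 - 81 \ell^2 (2|x_0| + 9 \ell).$$
Hence $|x_0| \leq 243 \ell$. A minimizing sequence, parametrized with constant speed, thus has a subsequence which converges uniformly with weakly convergent derivatives. The functional $\Phi$ is continuous and the length is lower semicontinuous under such limits. We obtain a minimizer $c_\ell$ satisfying (a), which we parametrize by arc length.

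Before $y$ first equals $-\ell$, we have $q_\ell = 0$ along the curve. This part can be replaced by a segment of length $3\ell$ parallel to the $y$-axis without changing $\Phi$. By minimality, it is that segment. The same applies after the last time that $y = \ell$. The remaining part goes from $y=-\ell$ to $y = \ell$ and has length at most $2\ell + 4 \eta$. It therefore satisfies $|y| \leq \ell + 2\eta < 2\ell$, proving (b).

For smoothness, write $q = q_\ell$ and consider $\R^3$ with the frame
$$X = \partial_x, \qquad Y = \partial_y + q \, \partial_w, \qquad W = \partial_w,$$
where $X,Y$ is an orthonormal basis of the horizontal bundle. The horizontal lift of $c_\ell$ is a minimizer. The twist along it is
$$P_1 X = - \dot y \, q_x W, \qquad P_1 Y = \dot x \, q_x W, \qquad P_1 W = 0.$$
By \eqref{Parallel}, a $\hat \nabla$-parallel form has constant $\mu = \lambda(W)$ and satisfies
\begin{equation} \label{ModelParallel}
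\frac{d}{dt} \lambda(X) = - \mu q_x \dot y, \qquad \frac{d}{dt} \lambda(Y) = \mu q_x \dot x.
\end{equation}
Apply Lemma~\ref{lemma:Three} with $F$ the identity. Case (iii) is excluded by minimality. In case (i), we would have $\mu \neq 0$, and so $q_x = 2 \phi(y/\ell) x = 0$ along $c_\ell$. This would give $\Phi(c_\ell) = \eta^3 \ell \int \phi > 0$. Hence the lift is normal, and $c_\ell$ is smooth. Since $\dot y$ takes both positive and negative values, (c) follows.
\end{proof}

\section{A minimizer with prescribed singular set} \label{sec:Example}

\subsection{The planar curve}
Let $K \subset [0,1]$ be non-empty, closed and nowhere dense. Choose distinct points $t_1, t_2, \dots$ in $(0,1) \setminus K$ whose set of cluster points is exactly $K$. To do so, take a sequence in $K$ which repeats each element of a countable dense subset infinitely often, and move its $k$-th term by less than $1/k$. Let $d_k >0$ be the distance from $t_k$ to $K \cup \{0,1\} \cup \{ t_j : j \neq k\}$, and define
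$$\ell_k = 10^{-3} 2^{-k} d_k^2, \qquad \eta_k = e^{-1/\ell_k}, \qquad L_k = L_{\ell_k}, \qquad I_k = [t_k, t_k + L_k].$$
The intervals $I_k \subset (0,1)$ are disjoint, and $I_k$ has distance at least $d_k/2$ from $K$.

Let $c = (x,y):[0,1] \to \R^2$ be the unit speed curve with $c(0) = 0$ and
$$\dot c(t) = \begin{cases} \dot c_{\ell_k}(t-t_k) & \text{if $t \in I_k$,} \\ (0,1) & \text{if $t \notin \bigcup_k I_k$.} \end{cases}$$
On $I_k$ we have $c(t) = c_{\ell_k}(t-t_k) + (x_k,y_k)$ for a constant vector $(x_k,y_k)$. By Proposition~\ref{prop:Model}, $|x_k| \leq 2$ and
$$S_k := y(I_k) = [y_k - 4 \ell_k, y_k + 4 \ell_k].$$
If $t<t'$ are not interior points of any $I_k$, then
$$y(t') - y(t) = t'-t - \sum_{I_k \subseteq [t,t']} (L_k - 8 \ell_k) \geq \tfrac{8}{9} (t'-t).$$
It follows that the $S_k$ are disjoint subintervals of $[0,y_*]$, where $y_* = y(1)$, and that $y(t) \in S_k$ only for $t \in I_k$. It also follows that
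\begin{equation} \label{Rest}
\Big| [0,y_*] \setminus \bigcup_k S_k \Big| = 1 - \sum_k L_k.
\end{equation}

\subsection{The sub-Riemannian structure}
Fix a smooth even function $\psi:\R \to [0,1]$ which is supported in $\{ 2 \leq |s| \leq 3\}$ and has $\int_2^3 \psi = \frac12$. Write
$$q_k(x,y) = q_{\ell_k}(x-x_k,y-y_k), \qquad \psi_k(y) = \psi\Big(\frac{y-y_k}{\ell_k}\Big),$$
and define
$$A(x,y) = \sum_k \eta_k \, q_k(x,y), \qquad B(y,w) = \sum_k \eta_k \, \psi_k(y) \, w^2.$$
The $k$-th terms vanish unless $y \in S_k$. On a compact set, their derivatives of order $j$ are bounded by $C_j \eta_k \ell_k^{-j} \leq C_j (j+1)! \, \ell_k$, which is summable. Hence $A$ and $B$ are smooth.

On $\R^5$ with coordinates $(x,y,z,w,v)$, let $(\calE,g)$ have the orthonormal basis
\begin{equation} \label{Frame}
X = \partial_x, \qquad Y = \partial_y + (A + z^{24}) \, \partial_w + (B + z^{25}) \, \partial_v, \qquad Z = \partial_z.
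\end{equation}
Write $W = \partial_w$ and $V = \partial_v$. Since
$$\ad_Z^{24} Y = 24! \, W + 25! \, z V, \qquad \ad_Z^{25} Y = 25! \, V,$$
the bundle $\calE$ is bracket-generating of step at most $26$. A curve is horizontal if and only if
\begin{equation} \label{Horizontal}
\dot w = (A + z^{24}) \dot y, \qquad \dot v = (B + z^{25}) \dot y,
\end{equation}
and its length is the Euclidean length of $(x,y,z)$. A bound on the length gives bounds on $(x,y,z)$, then on $w$, and then on $v$. Closed balls are thus compact, and the structure is complete.

Let $\gamma$ be the horizontal lift of $(c,0)$ starting at the origin. It has unit speed and length $1$. Since $\Phi(c_{\ell_k}) = 0$, the total change of $w$ over each $I_k$ is zero. By Proposition~\ref{prop:Model}~(b), $w$ can be non-zero only on the middle parts of the intervals $I_k$, where $\psi_k = 0$. Hence $B = B_w = 0$ along $\gamma$, and
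$$\gamma(t) = (x(t),y(t),0,w(t),0), \qquad \gamma(1) = (x(1),y_*,0,0,0).$$

\begin{remark}[The twist along $\gamma$]
The following computation describes \eqref{Frame} in terms of the twist. For the frame $X,Y,Z,W,V$, the twist along $\gamma$ is
$$P_1 X = - \dot y A_x W, \quad P_1 Y = \dot x A_x W, \quad P_1 W = - \dot y B_w V = 0, \quad P_1 Z = P_1 V = 0.$$
Its image lies in the span of $W$, so the form dual to $V$ is $\hat \nabla$-parallel and $\gamma$ is abnormal. The multiplier $\lambda(W)$ of a $\hat \nabla$-parallel form is constant along $\gamma$. On $I_k$ the curve is normal with $\lambda(W) = \mu_k/\eta_k$, where $\mu_k$ is the constant in \eqref{ModelParallel}. These multipliers are unbounded, as the velocity turns by a right angle within $I_k$. Between the intervals the twist vanishes, which lets the pieces fit together.

A competitor could save length by shifting the constraint on $w$ from one interval to another. The term $B$ leaves the twist along $\gamma$ unchanged, but records the square of any such shift in $v$. The powers of $z$ make $\calE$ bracket-generating, and they are so high that using them costs more length than it saves.
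\end{remark}

\subsection{Comparison of lengths}
In this subsection, $\sigma = (x,y,z,w,v):[0,L] \to \R^5$ denotes any unit speed horizontal curve from $\gamma(0)$ to $\gamma(1)$ with $L \leq 1$. Put $\zeta = \max |z|$.

For each $k$, we call $s_k = (y-y_k)/\ell_k$ the \emph{level} of $\sigma$. It starts below $-4$ and ends above $4$. We say that $k$ is \emph{reversed} if, for some $r \in [-3,4]$, the level equals $r$ at one time and $r-1$ at a later time. Let $\calR$ be the set of reversed indices.

\begin{proposition} \label{prop:Length}
We have
$$L \geq 1 + \zeta^2 + \frac12 \sum_{k \in \calR} \ell_k.$$
In particular, $L=1$ and $\gamma$ is a minimizer. Furthermore, for every $k$, the projection $(x,y)$ of $\sigma$ contains an arc of length $L_k$ which, after translation by $-(x_k,y_k)$, belongs to $\calC_{\ell_k}$ and satisfies $\Phi = 0$.
\end{proposition}

\begin{proof}
Along $\sigma$ we have $|x| \leq 1$. Since $z$ vanishes at both ends, $\zeta \leq \frac12$. As $|x_k| \leq 2$, we get $|A| \leq 10 \max_k \eta_k$, and \eqref{Horizontal} gives $|w| \leq 1$.

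Let $\bar L$ be the length of the planar curve $(x,y)$, and let $\bar L_k$ be the length of its part with $y \in S_k$. By Minkowski's inequality, $L^2 \geq \bar L^2 + 4 \zeta^2$, so $L \geq \bar L + 2 \zeta^2$. The function $y$ takes every value in $[0,y_*]$. From \eqref{Rest} and the area formula we obtain
\begin{equation} \label{Split}
L \geq 1 + 2 \zeta^2 + \sum_k (\bar L_k - L_k).
\end{equation}
We will estimate each term of the sum together with the quantity
$$v_k = \int_0^L \eta_k \psi_k(y) \, w^2 \, \dot y \, dt.$$

\smallskip
\emph{Step 1: Reversed indices.} If $k \in \calR$, then every level in some interval $(r-1,r) \subset [-4,4]$ is attained at least three times. Hence $\bar L_k \geq 10 \ell_k$, and
\begin{equation} \label{Reversed}
\bar L_k - L_k \geq \ell_k, \qquad |v_k| \leq \eta_k.
\end{equation}

\smallskip
\emph{Step 2: The other indices.} Let $k \notin \calR$, and let $\tau_r$ be the first time at which $s_k = r$. For $r \in [-3,4]$, we have $s_k < r$ before $\tau_r$ and $s_k > r-1$ after $\tau_r$. This gives the following description of $\sigma$.
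\begin{enumerate}[$\bullet$]
\item Outside $[\tau_{-3},\tau_4]$, we have $|s_k| > 3$, so $q_k = \psi_k = 0$.
\item On $[\tau_{-3},\tau_{-1}]$, we have $-4 < s_k \leq -1$, so $A = q_k = 0$.
\item On $[\tau_{-1},\tau_2]$, we have $-2 < s_k \leq 2$, so $A = \eta_k q_k$ and $\psi_k = 0$.
\item On $[\tau_2,\tau_4]$, we have $1 < s_k \leq 4$, so $A = q_k = 0$.
\end{enumerate}
Define
$$w_k^- = w(\tau_{-1}), \qquad w_k^+ = w(\tau_2), \qquad \Phi_k = \int_{\tau_{-1}}^{\tau_2} q_k \, \dot y \, dt.$$

Consider the arc of $(x,y)$ which ends at time $\tau_4$ and starts at the last earlier time with $s_k = -4$. It contains the part corresponding to $[\tau_{-3},\tau_4]$ and satisfies $y \in S_k$. Its translate by $-(x_k,y_k)$ is in $\calC_{\ell_k}$ and has $\Phi = \Phi_k$. By Lemma~\ref{lemma:Gain},
\begin{equation} \label{Good}
\bar L_k - L_k \geq - 4 \min\{ \eta_k, |\Phi_k|^{1/3} \}.
\end{equation}

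By \eqref{Horizontal}, we have $|w - w_k^-| \leq \zeta^{24}$ on $[\tau_{-3},\tau_{-1}]$ and $|w - w_k^+| \leq \zeta^{24}$ on $[\tau_2,\tau_4]$. We also have
\begin{equation} \label{Jump}
|w_k^+ - w_k^- - \eta_k \Phi_k| \leq \zeta^{24}.
\end{equation}
The one-form $\psi_k(y) \, dy$ is exact. Its integral over each of the two intervals just mentioned is therefore $\ell_k/2$, whichever way the curve moves. Using $|w| \leq 1$, we conclude that
\begin{equation} \label{Square}
v_k \geq \frac{\eta_k \ell_k}{2} \big( (w_k^-)^2 + (w_k^+)^2 \big) - 2 \zeta^{24} \bar L_k.
\end{equation}

\smallskip
\emph{Step 3: The end point condition.} Put
$$\delta = \zeta^{24} + \sum_{k \in \calR} \eta_k.$$
Since $v$ vanishes at both ends of $\sigma$, we have $\sum_k v_k = - \int z^{25} \dot y \, dt \leq \zeta^{24}$. Combining this with \eqref{Reversed}, \eqref{Square} and $\sum_k \bar L_k \leq 1$ gives
$$\sum_{k \notin \calR} \frac{\eta_k \ell_k}{2} \big( (w_k^-)^2 + (w_k^+)^2 \big) \leq 3 \delta.$$
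All terms are non-negative. For each $k \notin \calR$, it follows from \eqref{Eta} that
$$(w_k^+ - w_k^-)^2 \leq \frac{12 \delta}{\eta_k \ell_k} \leq \frac{3\delta}{\eta_k^2}.$$
As $\zeta^{24} \leq \delta^{1/2}$, inequality \eqref{Jump} now yields
\begin{equation} \label{PhiBound}
|\Phi_k| \leq 3 \, \delta^{1/2} \eta_k^{-2}.
\end{equation}

\smallskip
\emph{Step 4: Summation.} We bound the minimum in \eqref{Good} by the geometric mean. By \eqref{PhiBound} and \eqref{Eta},
$$4 \min\{ \eta_k, |\Phi_k|^{1/3} \} \leq 4 \eta_k^{1/2} |\Phi_k|^{1/6} \leq 5 \eta_k^{1/6} \delta^{1/12} \leq 5 \ell_k^2 \, \delta^{1/12}.$$
We have $5 \sum_k \ell_k^2 \leq \frac12$. By subadditivity and \eqref{Eta}, we also have
$$\delta^{1/12} \leq \zeta^2 + \sum_{k \in \calR} \ell_k.$$
Inserting these estimates together with \eqref{Reversed} and \eqref{Good} into \eqref{Split}, we obtain
$$L \geq 1 + 2 \zeta^2 + \sum_{k \in \calR} \ell_k - \frac12 \Big( \zeta^2 + \sum_{k \in \calR} \ell_k \Big).$$
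This implies the stated inequality.

Since $L \leq 1$, we must have $L =1$, $\zeta = 0$ and $\calR = \emptyset$. Then $\delta = 0$, so every $\Phi_k$ vanishes by \eqref{PhiBound}. Each arc from Step~2 therefore has length at least $L_k$, and \eqref{Split} forces equality for all $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:Main}~(b)}
By Proposition~\ref{prop:Length}, $\gamma$ is a minimizer. Each time outside $K$ has a neighborhood meeting only finitely many of the intervals $I_k$. On each $I_k$, the velocity $\dot c$ is smooth and equals $(0,1)$ near the ends. Hence $c$ and its lift $\gamma$ are smooth outside $K$.

Let $t \in K$. If $I_k$ meets the interval between $t$ and $t+h$, then $d_k \leq 2|h|$. The sum of $L_k$ over these indices is at most $9 \cdot 10^{-3} \cdot 4h^2$. Since $w = 0$ outside the intervals $I_k$ and $|A| \leq 1$ along $\gamma$, it follows that
$$|c(t+h) - c(t) - (0,h)| \leq h^2, \qquad |w(t+h)| \leq h^2.$$
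Thus $\gamma$ is differentiable at $t$, with $\dot y(t) = 1$. On the other hand, every $I_k$ contains a time with $\dot y = 0$ by Proposition~\ref{prop:Model}~(c), and these times accumulate at $t$. This proves (i) and (ii).

Finally, suppose that a unit speed minimizer $\sigma$ from $\gamma(0)$ to $\gamma(1)$ is $C^1$. It has $z \equiv 0$, so the $k$-th arc in Proposition~\ref{prop:Length} is traversed in time $L_k$. Along this arc, $y$ increases by $8 \ell_k \geq \frac89 L_k$, so $\dot y \geq \frac89$ at some time. Since $\Phi = 0$, we have $\dot y <0$ at another time. As $L_k \to 0$, this contradicts the uniform continuity of $\dot y$, and (iii) follows. \qed

\subsection{Proof of Corollary~\ref{cor:Main}}
Take $K = \{1/2\}$. Suppose that another structure has a smooth projection to $\R^5$ which sends horizontal curves to horizontal curves without increasing length. Then any unit speed horizontal lift of an arc of $\gamma$ is a minimizer. If the arc contains $\gamma(1/2)$ in its interior, the lift is not $C^1$, because its projection is not.

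To raise the rank, take a product with a Euclidean space. To raise the corank by $r$, add coordinates $v_1, \dots, v_r$ and add $\sum_{j=1}^r z^{25+j} \partial_{v_j}$ to $Y$. The brackets $\ad_Z^k Y$ with $24 \leq k \leq 25+r$ then span $W$, $V$ and all $\partial_{v_j}$, so the new structure is bracket-generating. In both cases $\gamma$ has a unit speed lift.

For the last statement, we use the lifting theorem of Rothschild and Stein \cite[Theorem~4]{RoSt76}. It states that if the brackets of length at most $s$ of some smooth vector fields span the tangent space at a point, then these fields are locally the projections of vector fields on a larger space which are free up to step $s$ and whose brackets of length at most $s$ span. Apply it to $X,Y,Z$ at $\gamma(1/2)$ with $s = 26$, and declare the lifted fields orthonormal. Near the chosen point, the resulting structure has the growth vector of the free nilpotent Lie algebra of rank $3$ and step $26$, so it is equiregular. A short arc of $\gamma$ around $t = 1/2$ lifts to the required minimizer. \qed

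\end{document}
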